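\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\tht}{\theta}
\newcommand{\vp}{\varphi}
\newcommand{\sg}{\sigma}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}

\begin{document}
\title{Non-uniqueness for SQG from data in critical Sobolev spaces}
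\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the unforced, inviscid surface quasi-geostrophic (SQG) equation loses uniqueness at exactly the critical regularity. There are arbitrarily small data in $H^2\cap C^1(\bbT^2)$, with $C^1$ velocity, from which infinitely many weak solutions emanate, all of them conserving the Hamiltonian. This is sharp: for $H^s$ data with $s>2$, such solutions agree with the classical one. The same data also have a solution which is classical away from one point and stays in $H^s\cap C^\alpha$ for all $s<2$ and $\alpha<1$. The main tool is a nonlinear stability estimate for SQG filaments which is uniform in the amount of stretching.
\end{abstract}

\section{Introduction}

\subsection{Main results}

We study the initial value problem for
\begin{equation}\label{eq:SQG}\tag{SQG}
\rd_t\tht+u\cdot\nb\tht=0,\qquad u=\nb^\perp\Lambda^{-1}\tht,
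\end{equation}
where $\tht$ is a mean-zero function on $\bbT^2=(\bbR/2\pi\mathbb Z)^2$, $\Lambda=(-\Delta)^{1/2}$ and $\nb^\perp=(\rd_2,-\rd_1)$. The natural energy is the Hamiltonian
\[
\cH(\tht)=\int_{\bbT^2}\tht\,\Lambda^{-1}\tht\ud x=\nrm{\tht}_{H^{-1/2}}^2 .
\]
The nonlinearity is a well-defined distribution for $\tht\in H^{-1/2}$; see \eqref{eq:bilinear}. A \emph{weak solution} is a distributional solution in $C([0,T];H^{-1/2})$. It is \emph{admissible} if $\cH(\tht(t))\le\cH(\tht_0)$ for all $t$.

Jeong and Kim \cite{JK} found data in the critical space $H^2$ with no solution in $L^\infty_tH^2$. Weak solutions with such data do exist, and one may hope that an energy condition selects one of them. Our first result shows that it does not.

\begin{maintheorem}[Non-uniqueness]\label{thm:A}
Let $\epsilon,T>0$ and $1<q\le2$. There is a datum $\tht_0$, smooth away from the origin, such that $\tht_0$ and $u_0=\nb^\perp\Lambda^{-1}\tht_0$ are $C^1$,
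\[
\nrm{\tht_0}_{H^2}+\nrm{\tht_0}_{B^3_{1,q}}+\nrm{\tht_0}_{C^1}+\nrm{u_0}_{C^1}<\epsilon,
\]
and \eqref{eq:SQG} has weak solutions $\tht^{(1)},\tht^{(2)},\dots$ with initial value $\tht_0$ satisfying
\[
\cH(\tht^{(J)}(t))=\cH(\tht_0)\qquad\text{for all }J\text{ and all }t\in[0,T].
\]
For every $t\in(0,T]$, the set $\{\tht^{(J)}(t):J\ge1\}$ is infinite.
\end{maintheorem}

Uniqueness fails even though the datum has a solution that is almost classical.

\begin{maintheorem}[An almost classical solution]\label{thm:B}
The datum of Theorem~\ref{thm:A} has a solution $\Theta$ which belongs to $C([0,T];H^s\cap C^\alpha)$ for all $s<2$ and $\alpha<1$, and is classical on $\bbT^2\setminus\{0\}$. It conserves the Hamiltonian and the distribution function of $\tht_0$, and $\nrm{\nb\Theta(t)}_{L^\infty}=\infty$ for every $t\in(0,T]$.
\end{maintheorem}

Both statements are optimal in the Sobolev scale, by the following weak--strong uniqueness principle.

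\begin{proposition}\label{prop:ws}
If \eqref{eq:SQG} has a solution in $L^\infty([0,T];H^2)$, then it is the only admissible weak solution with its initial value.
\end{proposition}

\begin{remark}
Some comments on the scope of these results follow.
\begin{itemize}
\item Data in $H^s$ with $s>2$, or in $B^2_{2,1}$, have a local solution in $L^\infty_tH^2$. For them admissible solutions are unique for a short time. Since $B^3_{1,q}\subset B^{1+2/p}_{p,q}$ for all $p\in[1,\infty]$, Theorem~\ref{thm:A} covers $B^2_{2,q}$ for every $q>1$, and $W^{1+2/p,p}$ for every $1<p<\infty$.
\item By Proposition~\ref{prop:ws}, our datum has no solution in $L^\infty([0,\delta];H^2)$ for any $\delta>0$. Thus Theorem~\ref{thm:A} contains the nonexistence theorem of \cite{JK}.
\item The solutions $\tht^{(J)}$ are obtained by convex integration, and we prove no regularity for them beyond $C_tH^{-1/2}$. We do not decide whether $\Theta$ is unique among bounded or square integrable solutions.
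\end{itemize}
\end{remark}

\subsection{Uniqueness theory for SQG}

Earlier work falls into the following groups.
\begin{itemize}
\item \textbf{Strong solutions and loss of regularity}. Local well-posedness holds in $H^s$ for $s>2$ \cite{CMT}, and solutions in $L^\infty_tH^2$ are unique within that class \cite{AB}. Ill-posedness in $H^2$ was proved in \cite{JK} and by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}; see \cite{CHR} for $W^{k,1}$. For supercritical data, solutions that lose regularity instantly were constructed in \cite{CMO,CMX}. These solutions are unique in suitable classes of classical solutions.
\item \textbf{Weak solutions}. Global existence is due to Resnick \cite{Res} and Marchand \cite{Mar}. Buckmaster, Shkoller and Vicol \cite{BSV} proved that weak solutions are not unique. This was refined in \cite{IM,DGR,IL,BJN}, and Dai \cite{Dai} recently reached $C_tL^p$ for all $p<3$. When the datum is smooth, weak--strong uniqueness forces such solutions to raise the Hamiltonian above its initial value; see \cite[Subsection C.2]{Dai}. Solutions with a prescribed nonincreasing Hamiltonian are also constructed in \cite{Dai}, but their initial values are rough and are produced by the iteration.
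\item \textbf{Forced equations}. Castro, Faraco, Mengual and Solera \cite{CFMS} proved non-uniqueness in supercritical Sobolev spaces by Vishik's instability method. They need an external force, and the critical exponent is excluded.
\end{itemize}
As far as we know, Theorem~\ref{thm:A} is the first non-uniqueness result for admissible solutions of the unforced equation from data of critical regularity.

\subsection{Related results for Euler}

Critical ill-posedness for the Euler equations goes back to Bourgain and Li \cite{BL}; see also Elgindi and Jeong \cite{EJ}. Admissible solutions were studied by De Lellis and Sz\'ekelyhidi \cite{DS}, and satisfy weak--strong uniqueness \cite{BDS}; see \cite{CZZ} for recent work. They are not unique for the vortex sheet \cite{Sz} or for power-law vortices \cite{Men}. Non-uniqueness for the unforced planar equations with vorticity in $L^1\cap L^p$ was obtained in \cite{Choi,Coi,HQSZ}. In these examples the initial velocity is not Lipschitz. Here it is $C^1$, and the singularity which permits branching is created by the flow.

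\section{Ingredients of the proof}

\subsection{The Osgood barrier}

We follow the strategy of \cite{DS,Sz} and first construct a \emph{subsolution}. This is a solution of the equation driven by a stress $R$, which has lost more energy than is needed to realize $R$ by fast oscillations. The energy deficit $\cE(t)$ must start from $\cE(0)=0$.

The stress extracts energy at a rate bounded by the velocity gradient. Heuristically, a structure of size $r$ can supply only a power of $r$ in energy. So if the velocity is log-Lipschitz, one expects $\cE'\lesssim\cE\log(1/\cE)$, and hence $\cE\equiv0$. We therefore need a solution that starts with a $C^1$ velocity and at once has gradients much larger than $\log(1/r)$ at scale $r$. A perturbative argument based on Gr\"onwall's inequality cannot follow such a solution, since it loses more than every power of $r$.

\subsection{Filaments}

As in \cite{EJ,JK}, our datum is a sum of bubbles, odd in both variables, at scales $r_k\to0$. The larger bubbles create a hyperbolic flow of Kiselev--\v Sver\'ak type \cite{KS}, which draws the $k$-th bubble into a filament. Three further ideas are needed.

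\medskip\noindent\textit{Stability under arbitrary stretching.} An SQG filament is unstable at a rate inversely proportional to its width \cite{SD}, although strain is known to have a stabilizing effect \cite{HA}. We show that in coordinates which follow the strain, the equation loses at most half a derivative, with a constant \emph{independent of the stretching}. Gevrey regularity therefore propagates. Different bubbles have disjoint supports, so they act on each other through analytic fields, which do not excite the instability. Nested layers in the nearly affine flow of larger ones were used in \cite{CMZZ}, and coordinates adapted to a background shear in \cite{CMX}.

\medskip\noindent\textit{Fast stretching.} In \cite{JK}, each bubble contributes to the strain only until it is deformed, and the $k$-th bubble is stretched by a small power of $k$. We spread each bubble along a hyperbola, so that it keeps contributing while it is deformed. The power then becomes as large as we like.

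\medskip\noindent\textit{A relay of energy.} We damp the filaments one at a time, from small to large. The energy taken from filament $k+1$ pays for the stress which starts to damp filament $k$. The deficit then grows exponentially, at a rate which is large thanks to the gradient of that filament. Passing a disturbance from small to large scales is also the principle of \cite{Coi}, where it is done through the instability of nested vortex rings.

\subsection{Notation and organization}

We write $\{f,g\}=\nb^\perp f\cdot\nb g$ and $\brk\xi=(1+|\xi|^2)^{1/2}$. Let
\[
\cN(f,g)=\tfrac12\{\Lambda^{-1}f,g\}+\tfrac12\{\Lambda^{-1}g,f\},\qquad \cN(\tht)=\cN(\tht,\tht)=u\cdot\nb\tht .
\]
With $\xi\wedge\eta=\xi_1\eta_2-\xi_2\eta_1$, the bilinear symbol of $\cN$ is
\begin{equation}\label{eq:symbol}
\mathfrak n(\xi,\eta)=\frac{\xi\wedge\eta}2\Big(\frac1{|\xi|}-\frac1{|\eta|}\Big),\qquad
|\mathfrak n(\xi,\eta)|\le\frac{|\xi+\eta|^2}{2\max(|\xi|,|\eta|)} .
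\end{equation}
Consequently,
\begin{equation}\label{eq:bilinear}
|\brk{\cN(f,g),h}|\lesssim\nrm f_{H^{-1/2}}\nrm g_{H^{-1/2}}\sum_\zeta|\zeta|^2|\hat h(\zeta)| ,
\end{equation}
which defines $\cN$ on $H^{-1/2}$. For a stress $R=(R_1,R_2)$ we put
\[
\cD R=(\rd_2^2-\rd_1^2)R_1+2\rd_1\rd_2R_2,\qquad \nrm R_*=4\int_{\bbT^2}(|R_1|+|R_2|)\ud x .
\]

Section~\ref{sec:key} proves the stability estimate. Section~\ref{sec:fil} constructs the filaments and proves Theorem~\ref{thm:B}. Theorem~\ref{thm:A} is proved in Section~\ref{sec:nonuniq} and Proposition~\ref{prop:ws} in Section~\ref{sec:ws}. By the symmetry $\tht\mapsto T^{-1}\tht(t/T,x)$ for $T>1$, and by restriction for $T<1$, it suffices to prove both theorems with $T=1$.

\section{The Key Lemma}\label{sec:key}

In this section we work on $\bbR^2$, with the unitary Fourier transform. Let $D_\vp=\operatorname{diag}(e^\vp,e^{-\vp})$, and let $M_\vp$ be the multiplier with symbol $|D_{-\vp}\xi|^{-1}$. Then $\Lambda^{-1}(W\circ D_{-\vp})=(M_\vp W)\circ D_{-\vp}$. The function $\omega_\vp(\xi)=|\xi|/|D_{-\vp}\xi|$ is homogeneous of degree zero and satisfies
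\begin{equation}\label{eq:omega}
\omega_\vp\le e^{|\vp|},\qquad\int_{\mathbb S^1}\omega_\vp^2=2\pi .
\end{equation}
The identity expresses that the ellipse $\{|D_{-\vp}\xi|\le1\}$ has area $\pi$. It is the reason for the uniformity in $\vp$ below. Set
\[
\nrm f_\cG=\big\Vert\brk\xi^3e^{2\brk\xi^{1/2}}\hat f\big\Vert_{L^2}.
\]

\begin{lemma}\label{lem:key}
There is an absolute constant $c_0>0$ with the following property. Let $\tau\le1$, $\sg\ge0$, $B>0$, and let $\vp$ be any continuous function on $[0,\tau]$. Suppose that $W,\Psi,F$ are real, smooth and compactly supported in space, and that
\[
\rd_tW+\{\sg M_{\vp(t)}W+\Psi,W\}=F\qquad\text{on }[0,\tau]\times\bbR^2 .
\]
If
\[
\nrm{W(0)}_\cG+\int_0^\tau\nrm F_\cG\ud t\le B,\qquad\sg B\le c_0,\qquad\sup_t\nrm{\nb\Psi}_\cG\le c_0,
\]
then for all $t\in[0,\tau]$,
\[
\big\Vert\brk\xi^3e^{\brk\xi^{1/2}}\widehat W(t)\big\Vert_{L^2}\le B,\qquad\nrm{\nb M_{\vp(t)}W(t)}_{L^\infty}\lesssim B .
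\]
\end{lemma}

\begin{proof}
We use a decreasing Gevrey radius \cite{LO} and separate the transport and reaction terms as in \cite{BM}. Fix $\ell\ge\sup_te^{2|\vp(t)|}$ and define
\[
m(\xi)=\min(\brk\xi,\ell)^{1/2},\qquad A(t,\xi)=\brk\xi^3e^{(2-t)m(\xi)},\qquad V=A|\widehat W| .
\]
The norms $X=\nrm V_{L^2}$ and $Y=\nrm{m^{1/2}V}_{L^2}$ are finite, and $X\le Y$. We have
\[
m(\eta+\zeta)\le m(\eta)+m(\zeta)\le2m(\eta)\brk\zeta^{1/2},\qquad|\nb_\xi A|\lesssim mA/\brk\xi .
\]
For real $\Phi$, the term $\brk{\{\Phi,AW\},AW}$ vanishes. Hence, writing $\xi=\eta+\zeta$ and $U(\eta)=A(\eta)|\eta||\widehat\Phi(\eta)|$,
\[
|\brk{A\{\Phi,W\},AW}|\lesssim\iint\frac{|A(\xi)-A(\zeta)|}{A(\eta)A(\zeta)}\,|\zeta|\,U(\eta)V(\zeta)V(\xi)\ud\eta\ud\zeta .
\]
We apply this with $\Phi=\Psi$, for which $\nrm U_{L^2}\le\nrm{\nb\Psi}_\cG$, and with $\Phi=\sg M_\vp W$, for which $U=\sg\omega_\vp V$.

\medskip\noindent\textit{(i) The region $|\eta|\le|\zeta|/2$.} The mean value theorem gives
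\[
|A(\xi)-A(\zeta)|\lesssim|\eta|\,m(\zeta)\brk\zeta^{-1}A(\zeta)A(\eta)\brk\eta^{-3},
\]
and $m(\zeta)\simeq m(\xi)$. By Young's inequality this region contributes at most $C\nrm{\brk\eta^{-2}U}_{L^1}Y^2$. For $\Phi=\Psi$ the $L^1$ norm is at most $C\nrm{\nb\Psi}_\cG$. For $\Phi=\sg M_\vp W$ it is at most $C\sg X$, because $\int\omega_\vp^2\brk\eta^{-4}\ud\eta\lesssim1$ by \eqref{eq:omega}.

\medskip\noindent\textit{(ii) The region $|\eta|>|\zeta|/2$.} Here $A(\xi)+A(\zeta)\lesssim A(\eta)A(\zeta)\brk\zeta^{-3}$, so the contribution is bounded by a constant times
\[
\iint U(\eta)\brk\zeta^{-2}V(\zeta)V(\xi)\ud\eta\ud\zeta .
\]
For $\Phi=\Psi$ this is at most $C\nrm{\nb\Psi}_\cG X^2$. For $\Phi=\sg M_\vp W$, the Cauchy--Schwarz inequality bounds it by
\begin{equation}\label{eq:reaction}
\sg XY\left(\int V(\xi)^2\int\frac{\omega_\vp(\eta)^2}{m(\eta)\brk{\xi-\eta}^4}\ud\eta\ud\xi\right)^{1/2}.
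\end{equation}
Now $m(\eta)^{-1}\le2\brk{\xi-\eta}^{1/2}/m(\xi)$, and
\[
\int\omega_\vp(\eta)^2\brk{\xi-\eta}^{-7/2}\ud\eta\lesssim\min(\ell,\brk\xi)=m(\xi)^2 .
\]
Indeed, the bound by $\ell$ follows from $\omega_\vp^2\le\ell$. For the bound by $\brk\xi$, use $|\xi-\eta|\ge\big||\xi|-|\eta|\big|$ and \eqref{eq:omega} to dominate the integral by $2\pi\int_0^\infty\brk{|\xi|-\varrho}^{-7/2}\varrho\ud\varrho$. Thus \eqref{eq:reaction} is at most $C\sg XY^2$.

\medskip
Since $\rd_tA=-mA$, we conclude that
\[
\frac12\frac{\mathrm d}{\mathrm dt}X^2+Y^2\le C\big(\sg X+\nrm{\nb\Psi}_\cG\big)Y^2+X\nrm F_\cG
\]
with an absolute constant $C$. Take $c_0=1/(3C)$. As long as $X\le2B$, the first term on the right is absorbed, and so $X\le B$. By continuity $X\le B$ on $[0,\tau]$. Letting $\ell\to\infty$ proves the first bound. The second follows from $\nrm{\nb M_\vp W}_{L^\infty}\lesssim\int\omega_\vp|\widehat W|\ud\xi$, the Cauchy--Schwarz inequality and \eqref{eq:omega}.
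\end{proof}

\section{Nested filaments}\label{sec:fil}

\noindent\textbf{1. The profile.} Fix $0<\nu<1-1/q$, so that $\nu<1/2$. Let $\kappa(s)$ be the multiple of $(\cosh2s)^{-5/2}$ with integral one, and set
\[
c_1=\kappa(1)-\kappa(2)\in(0,1),\qquad L=\frac{2000}{c_1\nu}.
\]
Call a compactly supported function \emph{Gevrey} if $|\rd^\beta f|\le C^{|\beta|+1}(\beta!)^{3/2}$ for some $C$. Then $|\hat f(\xi)|\lesssim e^{-c|\xi|^{2/3}}$, so all derivatives of $f$ have finite $\cG$ norm.

Take a nonzero Gevrey function $\chi_0\ge0$ supported in $[1,2]$. Take an odd Gevrey function $\chi_1$ supported in $[-L-1,L+1]$, with $0\le\chi_1\le1$ on $[0,\infty)$ and $\chi_1=1$ on $[1,L]$. Define $W_0$ in the first quadrant by
\[
W_0(\varrho e^{-s},\varrho e^s)=\chi_0(\varrho)\chi_1(s),
\]
and extend it to be odd in both variables. It is Gevrey, and its support does not meet the axes. The strain which the deformed profile induces at the origin is
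\[
K(\vp):=\rd_1\rd_2M_\vp W_0(0)=\frac3{2\pi}\int_{\bbR^2}\frac{z_1z_2}{|D_\vp z|^5}W_0(z)\ud z .
\]
In the above coordinates $|D_\vp z|^2=2\varrho^2\cosh2(\vp-s)$. After multiplying $\chi_0$ by a positive constant, we therefore have
\[
K(\vp)=\int_0^\infty\chi_1(s)\big[\kappa(\vp-s)-\kappa(\vp+s)\big]\ud s .
\]
For $\vp>0$ the bracket is positive. Also $K(0)=0$, $K'(0)>0$, and $e^{5\vp}K(\vp)$ has a positive limit at infinity. Hence, for $\vp\ge0$,
\begin{equation}\label{eq:K}
c\min(\vp,1)e^{-5\vp}\le K(\vp)\le1,\qquad\int_0^\infty K\le L+1,\qquad K\ge c_1\ \text{ on }[1,L].
\end{equation}
For the last bound, integrate over $\{s\in[1,L]:|s-\vp|\le1\}$. From now on, implicit constants may depend on $\nu$ and on the profile.

\medskip\noindent\textbf{2. Initial data.} With $n$ a large integer, set
\begin{equation}\label{eq:data}
\sg_k=k^{\nu-1},\quad h_k=k^{-1/2},\quad r_k=e^{-k^2},\qquad
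\tht_0(x)=\sum_{k\ge n}\sg_kr_kW_0(D_{-h_k}x/r_k).
\end{equation}
We check that the norms in Theorem~\ref{thm:A} tend to zero as $n\to\infty$. The terms have disjoint supports and gradients of size $\sg_k$, so $\tht_0\in C^1$ with norm $O(\sg_n)$. The $j$-th Littlewood--Paley piece of the $k$-th term has $L^1$ norm at most $C\sg_k2^{-3j}\min(2^jr_k,(2^jr_k)^{-1})$. Since $(r_k)$ is lacunary,
\[
\nrm{\tht_0}_{H^2}\lesssim\nrm{\tht_0}_{B^3_{1,q}}\lesssim\Big(\sum_{k\ge n}\sg_k^q\Big)^{1/q}\longrightarrow0 .
\]

Near the origin, the kernel of $\Lambda^{-1}$ on $\bbT^2$ has the form
\[
G(x)=\frac1{2\pi|x|}+G_0(x),
\]
with $G_0$ real analytic and even in each variable. Up to a small smooth term, the Hessian of $\Lambda^{-1}\tht_0$ near the origin is $\sum_k\sg_kH_k(x/r_k)$, where $H_k$ is the Hessian of $\Lambda^{-1}(W_0\circ D_{-h_k})$ on $\bbR^2$. The $H_k$ are uniformly Lipschitz and decay like $|x|^{-3}$, and $|H_k(0)|\lesssim K(h_k)\lesssim h_k$ by symmetry. Thus $|H_k(x)|\lesssim h_k+\min(|x|,|x|^{-1})$. As $\sum\sg_kh_k<\infty$ and $\sg_k\to0$, the series converges uniformly and its sum tends to zero with $n$. So $u_0\in C^1$, with small norm.

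\medskip\noindent\textbf{3. The truncated system.} We include a force, to be used in Section~\ref{sec:nonuniq}. Let $\gamma_k$ be smooth functions on $[0,1]$ with
\begin{equation}\label{eq:gammasmall}
0\le\gamma_k\le r_k .
\end{equation}
For $N\ge n$ and $n\le k\le N$, consider
\begin{equation}\label{eq:system}
\begin{aligned}
&\rd_t\tht_k+\{\psi,\tht_k\}=(\rd_2^2-\rd_1^2)S_k,&&\psi=\sum_{i=n}^N\psi_i,\quad\psi_i=\Lambda^{-1}\tht_i,\\
&\vp_k'=\sum_{n\le i<k}b_i,\quad\vp_k(0)=h_k,&&b_i(t)=\rd_1\rd_2\psi_i(t,0),
\end{aligned}
\end{equation}
where $\tht_k(0)$ is the $k$-th term of \eqref{eq:data} and
\[
S_k(t,x)=\gamma_k(t)\sg_kr_k^3e^{-2\vp_k(t)}W_0(D_{-\vp_k(t)}x/r_k).
\]
Each $b_i$ is a bounded linear functional of $\tht_i\in H^3$, and $S_k$ depends smoothly on $\vp_k$. The usual energy method, with bounds in $H^4$ and contraction in $H^3$, gives a unique local smooth solution. It continues as long as the $H^4$ norms and the $\vp_k$ are bounded and the $S_k$ stay supported near the origin. By uniqueness, each $\tht_k$ is odd in both variables.

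Define $W_k$ by $\tht_k(t,r_kD_{\vp_k}z)=\sg_kr_kW_k(t,z)$. Since $D_\vp$ preserves area and $\{x_1x_2,\cdot\}=x_1\rd_1-x_2\rd_2$, we get $W_k(0)=W_0$ and
\begin{equation}\label{eq:W}
\rd_tW_k+\{\sg_kM_{\vp_k}W_k+\Psi_k,W_k\}=F_k:=\gamma_k(\rd_2^2-e^{-4\vp_k}\rd_1^2)W_0,
\end{equation}
where
\[
\Psi_k(t,z)=r_k^{-2}\Big[\sum_{i<k}(\psi_i-b_ix_1x_2)+\sum_{i>k}\psi_i+G_0*\tht_k\Big]_{x=r_kD_{\vp_k}z}.
\]
Fix compact sets $\Omega,\Omega'$, disjoint from the axes, such that $\Omega$ is a neighborhood of $\supp W_0$ and $\Omega'$ is a neighborhood of $\Omega$.

\begin{proposition}\label{prop:fil}
If $n$ is large, the solution of \eqref{eq:system} exists on $[0,1]$. For $n\le k\le N$, the function $W_k$ is supported in $\Omega$ and is bounded in each $H^s$, and
\begin{gather}
\nrm{W_k-W_0}_{L^\infty}\lesssim\sg_k,\qquad\nrm{\Psi_k}_{L^\infty(\Omega)}\lesssim e^{-k},\label{eq:close}\\
\tfrac12\sg_kK(\vp_k)\le b_k\le2\sg_kK(\vp_k),\qquad h_k\le\vp_k\le\sqrt k .\label{eq:b}
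\end{gather}
The threshold for $n$ and all the bounds are independent of $k$, $N$ and the $\gamma_k$.
\end{proposition}

\begin{proof}
We argue by continuity. Assume that on $[0,\tau]$, for all $k$,
\begin{equation}\label{eq:boot}
\supp W_k\subset\Omega,\qquad\nrm{W_k}_{L^\infty}\le2\nrm{W_0}_{L^\infty},\qquad\tfrac12h_k\le\vp_k\le\sqrt k .
\end{equation}
Then $\nrm{\tht_i}_{L^1}\lesssim\sg_ir_i^3$, and $r_i\lesssim|y|\lesssim r_ie^{\sqrt i}$ on $\supp\tht_i$.

We claim that $\Psi_k$ extends holomorphically to a fixed complex neighborhood of $\Omega'$, where it is $O(e^{-k})$. For $z$ in such a neighborhood, $x=r_kD_{\vp_k}z$ satisfies $|x|\lesssim r_ke^{\sqrt k}$. We treat the three terms in turn.
\begin{itemize}
\item Let $i<k$. The function $\psi_i$ is holomorphic and $O(r_i^2)$ in a complex ball of radius $cr_i$. It is odd in both variables, so $|\psi_i-b_ix_1x_2|\lesssim r_i^{-2}|x|^4$ in half of that ball. Its contribution to $\Psi_k$ is $O((r_k/r_i)^2e^{4\sqrt k})$.
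\item Let $i>k$ and $y\in\supp\tht_i$. Then $x-y=r_ke^{\vp_k}v$, where
\[
v=(z_1,e^{-2\vp_k}z_2)-r_k^{-1}e^{-\vp_k}y .
\]
Here $|\operatorname{Re}v_1|\ge c$, because $\Omega'$ avoids the axes and $|y|\ll r_k$. Also $|\operatorname{Im}v|\le|\operatorname{Im}z|$. If the complex neighborhood is thin enough, then $\operatorname{Re}(v_1^2+v_2^2)\ge c^2/2$. So $G(x-y)$ is holomorphic in $z$ and is $O(r_k^{-1})$. The contribution is $O((r_i/r_k)^3)$.
\item The term $G_0*\tht_k$ contributes $O(r_k)$.
\end{itemize}
Since $r_{k+1}/r_k=e^{-2k-1}$, summing proves the claim.

Fix a Gevrey cutoff $\chi$, supported in $\Omega'$ and equal to one near $\Omega$. By Cauchy's estimates, $e^k\chi\Psi_k$ is Gevrey with uniform constants. Hence $\nrm{\nb(\chi\Psi_k)}_\cG\lesssim e^{-k}$. We may replace $\Psi_k$ by $\chi\Psi_k$ in \eqref{eq:W}, and $\nrm{F_k}_\cG\lesssim r_k$. For large $n$, Lemma~\ref{lem:key} applies with $B=\nrm{W_0}_\cG+1$. It bounds $W_k$ in every $H^s$ and shows that the velocity in \eqref{eq:W} is $O(\sg_k)$. Therefore $\nrm{\rd_tW_k}_{L^\infty}\lesssim\sg_k$, which completes \eqref{eq:close}. Since $F_k$ is supported in $\supp W_0$, the support of $W_k$ lies within distance $C\sg_k$ of $\supp W_0$.

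Next,
\[
b_k=\frac{3\sg_k}{2\pi}\int\frac{z_1z_2}{|D_{\vp_k}z|^5}W_k\ud z+O(\sg_kr_k^3),
\]
and $|D_{\vp_k}z|\gtrsim e^{\vp_k}$ on $\Omega$. By \eqref{eq:close}, \eqref{eq:K} and \eqref{eq:boot},
\[
|b_k/\sg_k-K(\vp_k)|\lesssim\sg_ke^{-5\vp_k}\lesssim(\sg_k/h_k)K(\vp_k).
\]
As $\sg_k/h_k\to0$, the bounds on $b_k$ follow for large $n$. They give $h_k\le\vp_k\le1+2k^\nu/\nu\le\frac12\sqrt k$. We have strictly improved \eqref{eq:boot} and bounded all Sobolev norms, so the solution extends to $[0,1]$.
\end{proof}

\noindent\textbf{4. Lower bound on the stretching.} Below, ``$k$ large'' refers to a threshold which is independent of $N$ and of the $\gamma_k$.

\begin{lemma}\label{lem:stretch}
For large $k\le N$, we have $e^{\vp_k(t)}\ge k^6$ whenever $k^{-\nu/4}\le t\le1$.
\end{lemma}

\begin{proof}
Put $\Phi_k=\vp_k-h_k$. Then $\Phi_k(0)=0$ and $\Phi_{k+1}'=\Phi_k'+b_k$, so $\Phi_k(t)$ is nondecreasing in both $k$ and $t$.

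\medskip\noindent\textbf{Claim I.} For large $k$, $\Phi_k(k^{-\nu/2})\ge L-1$.

\medskip\noindent Suppose not. Then $\vp_i(t)\le L$ for all $i\le k$ and $t\le k^{-\nu/2}$. In this range, \eqref{eq:K} and \eqref{eq:b} give $b_i\gtrsim\sg_i(\Phi_i+h_k)$. Fix an integer $j>1/\nu$, and choose integers $k/2\le i_0<\dots<i_j=k$ with gaps comparable to $k$. The functions $y_l=\Phi_{i_l}+h_k$ satisfy
\[
y_0\ge k^{-1/2},\qquad y_{l+1}(t)\gtrsim k^\nu\int_0^ty_l(s)\ud s .
\]
Hence $y_j(k^{-\nu/2})\gtrsim k^{(j\nu-1)/2}$. For large $k$ this contradicts $y_j\le L$.

\medskip\noindent\textbf{Claim II.} For large $i<N$ and $t\ge i^{-\nu/2}$, we have $\Phi_{i+1}(t)-\Phi_i(t)\ge18/i$.

\medskip\noindent Let $Z_i=\int_0^1(\Phi_i')^2\ud t$, so that $Z_n=0$. By \eqref{eq:K} and \eqref{eq:b},
\[
Z_{i+1}-Z_i\le4\sg_i\int_0^1K(\vp_i)\vp_i'\ud t+4\sg_i^2\le8L\sg_i .
\]
Thus $Z_i\le8Li^\nu/\nu$. By Claim I, $\Phi_i$ crosses the interval $[1,L-1]$ before time $t$. By the Cauchy--Schwarz inequality, the crossing lasts at least $(L-2)^2/Z_i$. During the crossing $\vp_i\in[1,L]$, so $b_i\ge c_1\sg_i/2$. Therefore
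\[
\Phi_{i+1}(t)-\Phi_i(t)\ge\frac{c_1\sg_i(L-2)^2}{2Z_i}\ge\frac{c_1\nu L}{64\,i}\ge\frac{18}i .
\]

\medskip
If $t\ge k^{-\nu/4}$, Claim II applies to all $i$ with $\sqrt k\le i<k$. Summing gives $\Phi_k(t)\ge6\log k$ for large $k$.
\end{proof}

\noindent\textbf{5. Removing the truncation.} For each fixed $k$, the functions $W_k$ and $\rd_tW_k$ are bounded in every $H^s$, and $\vp_k'$ is bounded, uniformly in $N$. Along a diagonal subsequence $N\to\infty$, each $W_k$ converges in $C([0,1];H^s)$ for all $s$, and each $\vp_k$ converges uniformly. For $0\le s<2$ and $0<\alpha<1$,
\[
\nrm{\tht_k}_{H^s}\lesssim r_k^{2-s}e^{s\sqrt k},\qquad\nrm{\tht_k}_{C^\alpha}\lesssim r_k^{1-\alpha}e^{\alpha\sqrt k},
\]
and these bounds are summable. So $\sum_{k\le N}\tht_k$ converges in $C([0,1];H^s\cap C^\alpha)$ to a function $\bar\tht$ with
\begin{equation}\label{eq:limit}
\rd_t\bar\tht+\cN(\bar\tht)=\cD\bar R,\qquad\bar R=\Big(\sum_kS_k,\,0\Big),\qquad\bar\tht(0)=\tht_0 .
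\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Take all $\gamma_k=0$ and let $\Theta=\bar\tht$. The truncated sums are smooth solutions of \eqref{eq:SQG} and converge uniformly. Hence $\Theta$ conserves the Hamiltonian and the distribution function. Only finitely many filaments meet the complement of any neighborhood of the origin, so $\Theta$ is classical there. By \eqref{eq:close} and $\supp W_k\subset\Omega$, we have $\nrm{\rd_2W_k}_{L^\infty}\gtrsim1$ for large $k$. For fixed $t>0$, Lemma~\ref{lem:stretch} then gives $\nrm{\rd_2\tht_k(t)}_{L^\infty}\gtrsim\sg_kk^6\to\infty$.
\end{proof}

\section{Non-uniqueness}\label{sec:nonuniq}

Fix the datum \eqref{eq:data}. A \emph{subsolution} is a pair $(\tht,R)\in C((0,1];L^2\times L^1)$, with $\tht$ of mean zero, such that $\rd_t\tht+\cN(\tht)=\cD R$ in distributions and
\begin{equation}\label{eq:sub}
\cE(t):=\cH(\tht_0)-\cH(\tht(t))>\nrm{R(t)}_*\qquad\text{for all }t\in(0,1].
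\end{equation}

\subsection{Extracting energy from the filaments}

\begin{proposition}\label{prop:sub}
The $\gamma_k$ can be chosen so that the pair $(\bar\tht,\bar R)$ in \eqref{eq:limit} is a subsolution.
\end{proposition}

\begin{proof}
\textbf{1. Choice of the damping.} Let $t_k=2k^{-\nu/4}$ and $I_k=[t_{k+1},t_k]$. For large $k$ we have $I_k\subset[k^{-\nu/4},1]$ and $|I_k|\gtrsim k^{-9/8}$. Fix a large $k_*$, and put $\gamma_k=0$ for $k<k_*$. For $k\ge k_*$ put
\[
\gamma_k(t)=r_k\,\eta_k(t)\,e^{k^4(t-t_k)},\qquad\Gamma_k(t)=\int_0^t\gamma_k(s)\ud s .
\]
Here $\eta_k$ is smooth, takes values in $[0,1]$, is supported in $I_k$, and equals one on $[t_{k+1}+k^{-4},t_k-k^{-4}]$. Then \eqref{eq:gammasmall} holds, and
\begin{equation}\label{eq:gamma}
\gamma_k\le8k^4\Gamma_k+r_k^{10},\qquad\Gamma_k(t_k)\ge r_k^2 .
\end{equation}
Indeed, for $t\le t_{k+1}+3k^{-4}$ we have $\gamma_k(t)\le r_ke^{3-k^4|I_k|}\le r_k^{10}$. For later $t\in I_k$, integration over $[t-2k^{-4},t-k^{-4}]$ gives $\Gamma_k(t)\ge e^{-2}k^{-4}r_ke^{k^4(t-t_k)}$.

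\medskip\noindent\textbf{2. The work done by the stress.} For the truncated system,
\[
\frac{\mathrm d}{\mathrm dt}\cH\Big(\sum_k\tht_k\Big)=2\sum_k\sg_kr_k^5\int_{\bbR^2}\big(\sg_kM_{\vp_k}W_k+\Psi_k+\vp_k'z_1z_2\big)F_k\ud z .
\]
The term with $z_1z_2$ vanishes after integration by parts. By Plancherel's theorem,
\[
\int M_{\vp_k}W_k\,F_k\ud z=-\gamma_ke^{-\vp_k}\int p_{\vp_k}\widehat W_k\overline{\widehat W_0}\ud\xi,\qquad
p_\vp(\xi)=\frac{\xi_2^2-e^{-4\vp}\xi_1^2}{(\xi_2^2+e^{-4\vp}\xi_1^2)^{1/2}} .
\]
For $\vp\ge0$ we have $|p_\vp|\le|\xi|$, and $p_\vp\to|\xi_2|$ as $\vp\to\infty$. By \eqref{eq:close} and Lemma~\ref{lem:stretch}, the last integral tends to $\int|\xi_2||\widehat W_0|^2\ud\xi>0$ as $k\to\infty$, uniformly for $t\in I_k$ and $N\ge k$. Finally,
\[
\int\Psi_kF_k\ud z=O(\gamma_ke^{-k})=o(\gamma_k\sg_ke^{-\vp_k}).
\]
So for $k_*$ large,
\[
\frac{\mathrm d}{\mathrm dt}\cH\Big(\sum_k\tht_k\Big)\le-c\sum_k\gamma_k\sg_k^2r_k^5e^{-\vp_k}.
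\]
We integrate in time, use that $\vp_k$ is nondecreasing, and let $N\to\infty$. This gives
\begin{equation}\label{eq:deficit}
\cE(t)\ge c\sum_{k\ge k_*}\sg_k^2r_k^5e^{-\vp_k(t)}\Gamma_k(t).
\end{equation}
In particular $\cE(t)>0$ for all $t>0$.

\medskip\noindent\textbf{3. Comparison with the stress.} For $t\ge t_{k_*}$ we have $\bar R=0$, so \eqref{eq:sub} holds. For $t\in I_k$ with $k\ge k_*$, only $S_k$ is nonzero. By \eqref{eq:gamma},
\[
\nrm{\bar R(t)}_*\lesssim\gamma_k\sg_kr_k^5e^{-2\vp_k}\lesssim\frac{k^4}{\sg_ke^{\vp_k}}\cdot\sg_k^2r_k^5e^{-\vp_k}\Gamma_k(t)+r_k^{15}.
\]
Lemma~\ref{lem:stretch} gives $k^4/(\sg_ke^{\vp_k})\le1/k$. So the first term on the right is $O(\cE(t)/k)$, by the $k$-th term of \eqref{eq:deficit}. Filament $k+1$ has already been damped at time $t$, and its term in \eqref{eq:deficit} gives
\[
\cE(t)\gtrsim\sg_{k+1}^2r_{k+1}^7e^{-\sqrt{k+1}}\gtrsim k\,r_k^{15}.
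\]
Hence $\nrm{\bar R(t)}_*\lesssim\cE(t)/k$, with a constant independent of $k_*$. Taking $k_*$ large proves \eqref{eq:sub}.
\end{proof}

\subsection{From subsolutions to solutions}

We now replace the stress by oscillations. The mechanism is that of \cite{BSV,IM}. Since we work in the energy space, a simple version which adds one plane wave at a time is enough. To the four directions $d$ we attach vectors $v_d$ by
\[
v_{(1,1)}=(1,0),\qquad v_{(1,-1)}=(-1,0),\qquad v_{(1,0)}=(0,1),\qquad v_{(0,1)}=(0,-1).
\]

\begin{lemma}\label{lem:wave}
Let $\tht\in C((0,1];L^2)$ have mean zero. Let $a(t,x)$ be a real trigonometric polynomial in $x$, whose coefficients are smooth and compactly supported in $(0,1]$. For a large integer $\lambda$, put $w=(2\lambda|d|)^{1/2}a\cos(\lambda d\cdot x)$. Then
\begin{gather*}
\rd_tw+\cN(\tht+w)-\cN(\tht)=\cD\big(\tfrac14a^2v_d+S\big),\qquad\nrm S_{C_tL^2}=O(\lambda^{-1/2}),\\
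\cH(w)=\int a^2\ud x+O(\lambda^{-1}),\qquad\cH(\tht+w)=\cH(\tht)+\int a^2\ud x+O(\lambda^{-1/2}).
\end{gather*}
The errors are uniform in $t$ and vanish outside the time support of $a$.
\end{lemma}

\begin{proof}
The symbol of $\cD$ is the vector $(\zeta_1^2-\zeta_2^2,-2\zeta_1\zeta_2)$, of length $|\zeta|^2$. So any $f$ of mean zero can be written as $\cD S$, with $S$ linear in $f$ and $\nrm S_{L^2}=\nrm{\Lambda^{-2}f}_{L^2}$.

Let $\mu=\lambda|d|$. The Fourier coefficients of $w$ are $(\mu/2)^{1/2}\hat a(\alpha)$, at the frequencies $\pm\lambda d+\alpha$, with $\alpha$ in a fixed finite set. This gives the formula for $\cH(w)$. It also gives $\nrm{\Lambda^{-1}w}_{L^2}=O(\lambda^{-1/2})$, and hence the formula for $\cH(\tht+w)$. Moreover $\nrm{\Lambda^{-2}\rd_tw}_{L^2}=O(\lambda^{-3/2})$, and by \eqref{eq:symbol},
\[
\nrm{\Lambda^{-2}\cN(\tht,w)}_{L^2}\lesssim\nrm\tht_{L^2}\sum_\eta|\hat w(\eta)|/|\eta|=O(\lambda^{-1/2}).
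\]

It remains to compute $\cN(w)$. For two frequencies near $\lambda d$, or two near $-\lambda d$, we have $\mathfrak n=O(1)$, and their sum has length about $2\mu$. These pairs contribute $O(\lambda^{-1})$ to $\Lambda^{-2}\cN(w)$. The other pairs contribute to $\cN(w)$ the sum
\[
\sum_{\alpha,\beta}\mu\,\mathfrak n(\lambda d+\alpha,-\lambda d+\beta)\,\hat a(\alpha)\hat a(\beta)e^{i\zeta\cdot x},\qquad\zeta=\alpha+\beta .
\]
With $\hat d=d/|d|$, Taylor expansion gives
\[
\mu\,\mathfrak n(\lambda d+\alpha,-\lambda d+\beta)=-\tfrac12(\hat d\wedge\zeta)(\hat d\cdot\zeta)+O(\lambda^{-1}).
\]
For each of the four directions, the leading term equals $\frac14(\zeta_1^2-\zeta_2^2,-2\zeta_1\zeta_2)\cdot v_d$. So the sum is $\cD(\frac14a^2v_d)$, up to a mean-zero error of size $O(\lambda^{-1})$.
\end{proof}

\begin{lemma}\label{lem:stage}
Let $(\tht,R)$ be a subsolution with deficit $\cE$, and let $J\ge1$. There is a subsolution $(\tht',R')$ with deficit $\cE'$ such that $\cE'\le\cE/2$ and $\cH(\tht'-\tht)\le128\,\cE$ on $(0,1]$. The difference $\tht'-\tht$ has no Fourier modes with $|\xi|\le J$.
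\end{lemma}

\begin{proof}
Let $g=\frac14(\cE-\nrm R_*)$, a positive continuous function on $(0,1]$. The functions $\rho_d=4\max(-R\cdot v_d,0)$ satisfy $R+\frac14\sum_d\rho_dv_d=0$ and $\sum_d\int\rho_d=\nrm R_*$. Add $3g(t)/|\bbT^2|$ to one of them. Then
\[
\cD\Big(R+\frac14\sum_d\rho_dv_d\Big)=0,\qquad\sum_d\int\rho_d\ud x=\cE-g .
\]
Choose smooth functions $\beta_j(t)$, $j\ge1$, compactly supported in $(0,1]$, with $\sum_j\beta_j^2=1$. We require the supports to be locally finite, and each $t$ to lie in at most two of them. Put $\epsilon_j=10^{-2}\min_{\supp\beta_j}g$. Since $\sqrt{\rho_d}\in C((0,1];L^2)$, there are real trigonometric polynomials $a_{j,d}$, smooth in time, with $\nrm{a_{j,d}^2-\rho_d}_{L^1}\le\epsilon_j$ on $\supp\beta_j$.

Apply Lemma~\ref{lem:wave} to the pairs $(j,d)$ one after another. At each step take $a=\beta_ja_{j,d}$, and take for $\tht$ the function obtained so far. Choose $\lambda$ so large that $w$ has no modes with $|\xi|\le J$, and that $\nrm S_*$ and both errors in $\cH$ are at most $\epsilon_j$. The procedure is locally finite in time. It produces $\tht'$, together with the stress
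\[
R'=\sum_{j,d}\Big(\frac14\beta_j^2(a_{j,d}^2-\rho_d)v_d+S_{j,d}\Big).
\]
At most eight waves are present at any time. Hence
\[
\nrm{R'}_*\le0.16\,g,\qquad|\cE'-g|\le0.16\,g .
\]
So $\nrm{R'}_*<\cE'\le\cE/2$. Each wave has $\cH(w)\le2\cE$, and the triangle inequality gives the bound on $\tht'-\tht$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take the datum \eqref{eq:data} with $n$ large. Let $(\bar\tht,\bar R)$ be the subsolution of Proposition~\ref{prop:sub}, with deficit $\cE$. Since $\bar\tht\in C([0,1];L^2)$ and $\bar\tht(0)=\tht_0$, the function $\cE$ is bounded and tends to zero as $t\to0$.

Fix $J$ and iterate Lemma~\ref{lem:stage}. After $l$ steps, both the deficit and the norm $\nrm\cdot_*$ of the stress are at most $2^{-l}\cE(t)$. The iterates converge in $H^{-1/2}$, uniformly on $(0,1]$, to a function $\tht^{(J)}$ with
\[
\cH(\tht^{(J)}(t))=\cH(\tht_0),\qquad\cH(\tht^{(J)}(t)-\bar\tht(t))\lesssim\cE(t).
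\]
The second bound shows that $\tht^{(J)}\in C([0,1];H^{-1/2})$ with initial value $\tht_0$. By \eqref{eq:bilinear} we can pass to the limit in the equation, so $\tht^{(J)}$ is a weak solution.

Finally, fix $t>0$. By construction $\tht^{(J)}(t)$ and $\bar\tht(t)$ have the same Fourier modes for $|\xi|\le J$. If $\{\tht^{(J)}(t)\}_{J\ge1}$ were finite, one of its elements would equal $\bar\tht(t)$. This is impossible, because $\cH(\bar\tht(t))<\cH(\tht_0)$.
\end{proof}

\section{Weak--strong uniqueness}\label{sec:ws}

\begin{proof}[Proof of Proposition~\ref{prop:ws}]
This is the relative energy argument of \cite{BDS}, with a frequency cutoff. Let $\Theta\in L^\infty_tH^2$ be a solution, and let $\tht$ be an admissible weak solution with the same datum $\tht_0$. Let $P_J$ be the projection on the modes $|\xi|\le J$, with $J\ge2$, and put $\Theta_J=P_J\Theta$. Then
\[
\rd_t\Theta_J+\cN(\Theta_J)=E_J:=\cN(\Theta_J)-\cN(\Theta)+(1-P_J)\cN(\Theta).
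\]
Since $\nrm{\cN(f,g)}_{L^2}\lesssim\nrm f_{H^{3/2}}\nrm g_{H^{3/2}}$, we have $\nrm{E_J}_{H^{-1/2}}\lesssim J^{-1/2}$. Put $\vartheta=\tht-\Theta_J$ and
\[
y(t)=\cH(\tht_0)-2\brk{\tht,\Lambda^{-1}\Theta_J}+\cH(\Theta_J).
\]
Admissibility gives $\cH(\vartheta)\le y$, and $y(0)=\cH(\tht_0-P_J\tht_0)\lesssim J^{-1}$.

Polarizing the identity $\brk{\cN(f),\Lambda^{-1}f}=0$ gives
\[
2\brk{\cN(\Theta_J,\vartheta),\Lambda^{-1}\Theta_J}+\brk{\cN(\Theta_J),\Lambda^{-1}\vartheta}=0 .
\]
Testing the equation for $\tht$ with $\Lambda^{-1}\Theta_J$, we therefore find
\[
y'=2\brk{\cN(\vartheta),\Lambda^{-1}\Theta_J}-2\brk{\vartheta,\Lambda^{-1}E_J}.
\]
Now $\sum_{|\zeta|\le J}|\zeta||\widehat\Theta(\zeta)|\lesssim\sqrt{\log J}\,\nrm\Theta_{H^2}$. By \eqref{eq:bilinear}, $y'\lesssim\sqrt{\log J}\,y+J^{-1}$. Hence $y\lesssim J^{-1}e^{C\sqrt{\log J}}$ on $[0,T]$. Letting $J\to\infty$ gives $\tht=\Theta$.
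\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AB} J. Azzam and J. Bedrossian, \emph{Bounded mean oscillation and the uniqueness of active scalar equations}, Trans. Amer. Math. Soc. 367 (2015).
\bibitem{BM} J. Bedrossian and N. Masmoudi, \emph{Inviscid damping and the asymptotic stability of planar shear flows in the 2D Euler equations}, Publ. Math. IH\'ES 122 (2015).
\bibitem{BL} J. Bourgain and D. Li, \emph{Strong ill-posedness of the incompressible Euler equation in borderline Sobolev spaces}, Invent. Math. 201 (2015).
\bibitem{BDS} Y. Brenier, C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{Weak-strong uniqueness for measure-valued solutions}, Comm. Math. Phys. 305 (2011).
\bibitem{BJN} E. Bru\`e, R. Jin and Q.-H. Nguyen, \emph{Flexibility for the SQG equation with an $L^{4/3+}$ active scalar}, arXiv:2608.16641.
\bibitem{BSV} T. Buckmaster, S. Shkoller and V. Vicol, \emph{Nonuniqueness of weak solutions to the SQG equation}, Comm. Pure Appl. Math. 72 (2019).
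\bibitem{CFMS} \'A. Castro, D. Faraco, F. Mengual and M. Solera, \emph{Unstable vortices, sharp non-uniqueness with forcing, and global smooth solutions for the SQG equation}, arXiv:2502.10274.
\bibitem{CMX} Q. Chen, C. Miao and Y. Xie, \emph{Instantaneous gap loss of Sobolev regularity for the surface quasi-geostrophic equation}, arXiv:2610.12011.
\bibitem{CZZ} A. Cheskidov, Z. Zeng and D. Zhang, \emph{Admissible solutions of the Euler equations}, arXiv:2610.22491.
\bibitem{Choi} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.
\bibitem{Coi} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, Parts I and II}, arXiv:2610.30655 and arXiv:2611.10211.
\bibitem{CMT} P. Constantin, A. Majda and E. Tabak, \emph{Formation of strong fronts in the 2-D quasigeostrophic thermal active scalar}, Nonlinearity 7 (1994).
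\bibitem{CMZ} D. C\'ordoba and L. Mart\'inez-Zoroa, \emph{Non existence and strong ill-posedness in $C^k$ and Sobolev spaces for SQG}, Adv. Math. 407 (2022).
\bibitem{CMO} D. C\'ordoba, L. Mart\'inez-Zoroa and W. O\.za\'nski, \emph{Instantaneous continuous loss of regularity for the SQG equation}, arXiv:2409.18900.
\bibitem{CMZZ} D. C\'ordoba, L. Mart\'inez-Zoroa and F. Zheng, \emph{Finite time singularities to the 3D incompressible Euler equations for solutions in $C^\infty(\bbR^3\setminus\{0\})\cap C^{1,\alpha}\cap L^2$}, Ann. PDE 11 (2025).
\bibitem{CHR} E. Cozzi, N. Harrison and Z. Radke, \emph{Strong ill-posedness for the surface quasi-geostrophic equations in $W^{k,1}(\bbR^2)$}, arXiv:2611.34893.
\bibitem{Dai} M. Dai, \emph{Hamiltonian loss for inviscid SQG in $L^p$ with $p<3$}, arXiv:2612.34843.
\bibitem{DGR} M. Dai, V. Giri and R.-O. Radu, \emph{An Onsager-type theorem for SQG}, arXiv:2407.02582.
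\bibitem{DS} C. De Lellis and L. Sz\'ekelyhidi Jr., \emph{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 195 (2010).
\bibitem{EJ} T. M. Elgindi and I.-J. Jeong, \emph{Ill-posedness for the incompressible Euler equations in critical Sobolev spaces}, Ann. PDE 3 (2017).
\bibitem{HA} B. J. Harvey and M. H. P. Ambaum, \emph{Instability of surface-temperature filaments in strain and shear}, Q. J. R. Meteorol. Soc. 136 (2010).
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song and W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.
\bibitem{IL} P. Isett and S. Looi, \emph{A proof of Onsager's conjecture for the SQG equation}, arXiv:2407.02578.
\bibitem{IM} P. Isett and A. Ma, \emph{A direct approach to nonuniqueness and failure of compactness for the SQG equation}, Nonlinearity 34 (2021).
\bibitem{JK} I.-J. Jeong and J. Kim, \emph{Strong illposedness for SQG in critical Sobolev spaces}, Anal. PDE 17 (2024); arXiv:2107.07739.
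\bibitem{KS} A. Kiselev and V. \v Sver\'ak, \emph{Small scale creation for solutions of the incompressible two-dimensional Euler equation}, Ann. of Math. 180 (2014).
\bibitem{LO} C. D. Levermore and M. Oliver, \emph{Analyticity of solutions for a generalized Euler equation}, J. Differential Equations 133 (1997).
\bibitem{Mar} F. Marchand, \emph{Existence and regularity of weak solutions to the quasi-geostrophic equations in the spaces $L^p$ or $\dot H^{-1/2}$}, Comm. Math. Phys. 277 (2008).
\bibitem{Men} F. Mengual, \emph{Non-uniqueness of admissible solutions for the 2D Euler equation with $L^p$ vortex data}, Comm. Math. Phys. 405 (2024).
\bibitem{Res} S. Resnick, \emph{Dynamical problems in non-linear advective partial differential equations}, Ph.D. thesis, University of Chicago, 1995.
\bibitem{SD} R. K. Scott and D. G. Dritschel, \emph{A self-similar cascade of instabilities in the surface quasigeostrophic system}, arXiv:1309.6866.
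\bibitem{Sz} L. Sz\'ekelyhidi Jr., \emph{Weak solutions to the incompressible Euler equations with vortex sheet initial data}, C. R. Math. Acad. Sci. Paris 349 (2011).
\end{thebibliography}

\end{document}
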